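\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\PHP}{\mathit{PHP}}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\norm}[1]{\lVert #1\rVert}

\title{Superpolynomial Res(2) Lower Bounds for the Weak\\ Pigeonhole Principle with Arbitrarily Many Pigeons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that $\Res(2)$, the extension of resolution that reasons with 2-DNF formulas, has no polynomial-length refutations of the weak pigeonhole principle with $n$ holes, no matter how many pigeons there are. The lower bound is $n^{\Omega(\log n)}$ for $n^2$, or any polynomial number of, pigeons, and $\exp(\Omega(\log^{4/3} n))$ in general. This settles a question that has been open since the early 2000s, when the corresponding bounds for resolution were obtained by Raz and Razborov. The result also holds over every bipartite graph, with the minimum left degree in place of $n$. The proof views 2-DNFs as graphs and combines the duality between matchings and covers with a container-type sampling argument.
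\end{abstract}

\section{Introduction}
\label{sec:intro}

Proof complexity asks how long a certificate of unsatisfiability has to be when it must be written in a given proof system. Lower bounds for concrete systems are the unconditional evidence we have for $\mathsf{NP}\neq\mathsf{coNP}$. They also tell us which forms of reasoning a given combinatorial fact really needs.

The system studied in this paper lies one step above resolution. In \emph{$k$-DNF resolution}, or $\Res(k)$, introduced by Kraj\'{\i}\v{c}ek~\cite{Kra01}, a proof line is a disjunction of conjunctions of at most $k$ literals. Resolution is the case $k=1$. Already for $k=2$ a line can describe how the choice made by one object limits the choices of another, and several methods that work for clauses have resisted this step.

The best-known example concerns the \emph{pigeonhole principle}. Let $G$ be a bipartite graph whose left vertices are called pigeons and whose right vertices are called holes. The formula $\PHP(G)$ has a variable $x_{ij}$ for each edge $\{i,j\}$ of $G$ and consists of the \emph{pigeon axioms} and \emph{hole axioms}
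\begin{subequations}
\begin{align}
 &\textstyle\bigvee_{j\in N(i)} x_{ij} && \text{for each pigeon } i, \label{eq:pigeon}\\
 &\overline{x}_{ij}\vee\overline{x}_{i'j} && \text{for each hole } j \text{ and distinct } i,i'\in N(j). \label{eq:hole}
\end{align}
\end{subequations}
For the complete graph with $m$ pigeons and $n<m$ holes we write $\PHP^m_n$. Adding pigeons can only make refutations shorter. When $m$ is much larger than $n$ one speaks of the \emph{weak} pigeonhole principle, and its complexity measures how well a proof system can count approximately.

The value $m=n^2$ is where random restrictions stop working. For resolution this barrier was overcome a quarter of a century ago. For $\Res(2)$ it has remained in place, and to the best of our knowledge polynomial-length refutations of $\PHP^{n^2}_n$ had not been ruled out. We rule them out here. The review below is limited to resolution and $\Res(k)$; see~\cite{Razb02} for a broader survey.

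\subsection{Previous Work}

Haken~\cite{Hak85} proved that $\PHP^{n+1}_n$ is exponentially hard for resolution, and the argument was extended to give the bound $\exp(\Omega(n^2/m))$~\cite{BT88,BP96,BW01}. Buss and Pitassi~\cite{BP97} showed that very many pigeons do help, by constructing refutations of length $\exp(O(\sqrt{n\log n}))$. The first superpolynomial lower bound for general resolution with $m\ge n^2$ is due to Raz~\cite{Raz04}, and it is exponential. Razborov~\cite{Razb01,Razb03,Razb04} then developed the \emph{pseudo-width} method, which gives $\exp(\Omega(n/\log^2 m))$ and also covers the functional and onto versions. De Rezende, Nordstr\"om, Risse and Sokolov~\cite{dRNRS25} carried pseudo-width over to sparse expander graphs, and expressed the hope that it would lead to progress for other proof systems.

For $\Res(2)$, Atserias, Bonet and Esteban~\cite{ABE02} proved an exponential lower bound for $m=O(n)$. The switching lemma of Segerlind, Buss and Impagliazzo~\cite{SBI04} extended this to $\Res(k)$ for $k$ up to $\sqrt{\log n/\log\log n}$, and Razborov~\cite{Razb15} reached $k=\Omega(\log n/\log\log n)$ for $m=2n$. All of these proofs use random restrictions, and none of them reaches $n^2$ pigeons even for $k=2$. In the other direction, Maciel, Pitassi and Woods~\cite{MPW02}, building on~\cite{PWW88}, gave quasipolynomial refutations in $\Res(k)$ for polylogarithmic $k$. Hence the hardness of the weak pigeonhole principle ends somewhere between $k=1$ and $k=\mathrm{polylog}(n)$, and for $m\geq n^2$ it was not known whether it ends already at $k=2$.

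The case $k=2$ has attracted attention for other reasons as well. Kraj\'{\i}\v{c}ek~\cite{Kra01} linked it to the resolution complexity of Ramsey's theorem. Carlucci, Galesi and Lauria~\cite{CGL11} used a $\Res(2)$ hardness assumption for the weak pigeonhole principle to get conditional lower bounds for Paris--Harrington formulas.

Lower bounds beyond resolution and beyond $n^2$ pigeons are known for several related formulas. These include the binary encoding of the principle~\cite{DGM19} and a relativized version~\cite{AMO15}, as well as, in algebraic systems, the weak rank principle~\cite{GGRT26}. None of these results is known to imply a bound for $\PHP^m_n$. The recent degree--size relation of Pang~\cite{Pang26} handles systems stronger than $\Res(2)$, but it needs a degree lower bound that is large compared to the number of variables, which is not the case here.

\subsection{Our Results}

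We start with the case that has been the focus of the problem. Formal statements are in Section~\ref{sec:formal}.

\begin{theorem}[Informal]\label{th:poly}
For every $m=n^{O(1)}$, and in particular for $m=n^2$, refuting $\PHP^m_n$ in $\Res(2)$ requires length $n^{\Omega(\log n)}$.
\end{theorem}

The bound degrades slowly enough with $m$ that no number of pigeons makes the formula easy.

\begin{theorem}[Informal]\label{th:any}
For every $m>n$, refuting $\PHP^m_n$ in $\Res(2)$ requires length $\exp(\Omega(\log^{4/3}n))$.
\end{theorem}

Both theorems are special cases of a bound for graph formulas, which makes no assumption about expansion.

\begin{theorem}[Informal]\label{th:graph}
If $G$ has $m$ pigeons, each of degree at least $d$, then refuting $\PHP(G)$ in $\Res(2)$ requires length $\exp(\Omega(\log^4 d/\log^2 m))$.
\end{theorem}

The results hold even for a semantic system in which any sound inference from two premises is allowed and the hole axioms may be used for free. We stress that the bounds are quasipolynomial rather than exponential, and that we prove them only for $k=2$ and for the axioms \eqref{eq:pigeon}--\eqref{eq:hole}.

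\subsection{Techniques}

A restriction can put at most $n$ pigeons into holes. With $n^2$ pigeons it is therefore unlikely to satisfy a given line, even a very wide one. Pseudo-width gets around this for clauses by deciding which pigeons to place depending on the current line, and it analyses the pigeons one at a time. For 2-DNFs this no longer works directly, because placing one pigeon may forbid every hole for another. Our proof is mostly about controlling such side effects.

We think of the variables as \emph{points}, and call a set of points with at most one point per hole a \emph{placement}. Each line $B$ has a graph $E_B$ on the points such that a placement can be extended to an assignment that falsifies $B$ and respects the hole axioms exactly when the placement contains no edge of $E_B$. We move through the refutation from the last line towards the axioms, holding a placement $\rho$ that contains no edge of the current line $F$.

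A \emph{certificate} for an earlier line $B$ is a large and well-spread fractional matching in $E_B\setminus E_F$. It is a supply of edges, almost any one of which could be added to $\rho$ in order to exclude $B$. Axioms have certificates from the start. If both premises of $F$ have certificates, then we add one edge of each to $\rho$, which contradicts the soundness of the inference. So the goal is to reach a position where all earlier lines are certified.

The natural attempt is to jump to the earliest line $F'$ without a certificate. By duality, the graph of $F'$ has a cheap vertex cover, and we add this cover to a set $X$ of points that we intend to keep false. All lines before $F'$ were certified, so it seems that we are done. The flaw is that the jump can destroy certificates, since their edges may be edges of $F'$ and their points may lie in $X$. We repair this by proceeding in stages, with a parameter $\alpha$.
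\begin{enumerate}
\item Each stage uses certificates and covers that are ten times smaller than those of the previous stage. Certificates inherited from earlier stages are then large enough to survive the jump.
\item Before jumping, we make sure that only a $1/\alpha$ fraction of the certificates issued in the present stage will be destroyed.
\item Hence $\log_\alpha L$ stages suffice for a refutation of length $L$. For $m=n^{O(1)}$ we can afford $\alpha=n^{\Omega(1)}$ and $\Omega(\log n)$ stages, which gives $L\ge n^{\Omega(\log n)}$.
\end{enumerate}

The difficulty lies in part 2. Edges that occur in many certificates are handled by adding a few of them to $\rho$ greedily, which excludes every line containing many such edges. Points that occur in many certificates are handled by a \emph{surcharge}, so that cheap covers avoid them. But then some lines lose their cheap covers, and they receive certificates that live on surcharged points. The cover of $F'$ may contain all of those points. Protecting them by a further surcharge would multiply the weights by $\alpha$ in every stage, and this yields no more than a polynomial lower bound.

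Instead, we make surcharged points true \emph{even if they lie in $X$}. To show that this is usually harmless, we draw a large sample of surcharged points, called \emph{guards}, and make covers pay for the guards they contain. A fingerprint argument shows that when $X$ misses most of the guards, nearly all surcharged points have nearly all of their neighbours in $X$ already. Making such a point true has almost no side effects. Guards are not themselves made true unless many certificates depend on them. This lets the guards vastly outnumber the edges added to $\rho$, and the same sampling parameters then work in every stage.

Several ingredients have well-known ancestors. The passage to graphs plays the role of the monotone normal form of~\cite{BP97}, and it rests on the classical fact that solutions of 2-CNFs are closed under majority~\cite{Sch78}. Assignments that send a pigeon to several holes are used for resolution in~\cite{Razb01,KPS26}. Measuring a line by its covering number comes from~\cite{SBI04}, and eliminating lines greedily comes from~\cite{CEI96,BP96}. The fingerprint argument is in the style of the container method of Kleitman and Winston~\cite{KW82}.

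\subsection{Outline of This Paper}

Section~\ref{sec:prelim} collects definitions and standard facts, and Section~\ref{sec:tools} presents two tools. The lower bound is proved in Section~\ref{sec:lb}. Section~\ref{sec:concl} discusses what remains open.

\section{Preliminaries}
\label{sec:prelim}

We write $\log$ for the binary and $\ln$ for the natural logarithm. For a real function $f$ and a finite set $Y$ we let $f(Y)=\sum_{v\in Y}f(v)$. The bracket $[P]$ is $1$ if the statement $P$ holds and $0$ otherwise.

\subsection{Proof Complexity}

A \emph{2-DNF} is a disjunction of conjunctions of at most two literals, and the empty 2-DNF $\bot$ is false. A $\Res(2)$ refutation of a CNF formula is a sequence of 2-DNFs ending in $\bot$. Each line is a clause of the formula, a tautology $x\vee\overline x$, or the conclusion of a weakening, $\wedge$-introduction, $\wedge$-elimination or cut rule~\cite{Kra01,SBI04}. We use only that these rules are sound and have at most two premises. Call an assignment to the variables of $\PHP(G)$ \emph{legal} if it satisfies all hole axioms.

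\begin{definition}[Semantic refutation]
A \emph{semantic $\Res(2)$ refutation} of $\PHP(G)$ is a sequence of 2-DNFs, called \emph{lines}, that ends in $\bot$ and in which every line $B$ is of one of the following kinds:
\begin{enumerate}
\item $B$ is a pigeon axiom;
\item $B$ is true under all legal assignments;
\item $B$ has two earlier lines as \emph{premises} (possibly equal), and every legal assignment that satisfies both premises satisfies $B$.
\end{enumerate}
Lines of the first two kinds are called \emph{axioms}. The \emph{length} is the number of lines.
\end{definition}

Every $\Res(2)$ refutation of $\PHP(G)$ is a semantic refutation of the same length.

\subsection{Concentration Inequalities}

We need one form of the Chernoff bound.

\begin{fact}\label{fact:chernoff}
If $S$ is a sum of independent $0$-$1$ random variables with expectation $s$, then $\Pr[S\le s/2]\le e^{-s/8}$.
\end{fact}

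\subsection{Graph Theory}

Apart from $G$, a \emph{graph} on a finite set $V$ will mean a family $E$ of subsets of $V$ of size at most two, called \emph{edges}. Thus we allow loops $\{v\}$ and the empty edge. We let $N_E(v)=\{u\ne v:\{u,v\}\in E\}$ and $N_E(W)=\bigcup_{v\in W}N_E(v)$. A \emph{cover} of $E$ is a set $X\subseteq V$ that intersects every edge. Note that
\begin{equation}\label{eq:outside}
\text{if $X$ is a cover and $v\notin X$, then $\{v\}\notin E$ and $N_E(v)\subseteq X$.}
\end{equation}

For $\mu:E\to\mathbb R_{\ge0}$, the \emph{mass} is $|\mu|=\mu(E)$ and the degree of a point is $\deg_\mu(v)=\sum_{e\ni v}\mu(e)$. We regard $\mu$ as zero outside $E$. Given \emph{capacities} $c:V\to[0,\infty]$, we say that $\mu$ \emph{respects} $c$ if $\deg_\mu(v)\le c(v)$ for all $v$. Scaling down the edges at each overloaded point in turn proves the following.

\begin{fact}[Trimming]\label{fact:trim}
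For all $\mu$ and $c$ there is a $\mu'\le\mu$ that respects $c$ and has mass at least $|\mu|-\sum_v\max\{0,\deg_\mu(v)-c(v)\}$.
\end{fact}

A \emph{fractional cover} is a vector $z\in[0,1]^V$ with $z(e)\ge1$ for all $e\in E$. The next fact is linear programming duality.

\begin{fact}[Duality]\label{fact:lp}
Suppose that every edge contains a point of finite capacity. Then the largest mass of a $\mu$ respecting $c$ equals the least value of $\sum_{v:\,c(v)<\infty}c(v)z(v)$ over the fractional covers $z$ that vanish on all points of infinite capacity.
\end{fact}

\section{Two Key Technical Tools}
\label{sec:tools}

From now on, let $G$ have minimum left degree at least $d\ge2$. Fix a semantic refutation $\pi$ of $\PHP(G)$ of length $L$, and let $m$ be the number of pigeons whose axioms occur in $\pi$. Then
\begin{equation}\label{eq:mL}
d<m\le L,
\end{equation}
since any $d$ pigeons can be matched to holes and $\pi$ is sound.

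For each of these $m$ pigeons $i$, choose a set $V_i$ of exactly $d$ of its variables. The elements of $V=\bigcup_iV_i$ are called \emph{points}. We write $V^j$ for the set of points that belong to hole $j$. A \emph{placement} is a set of points with at most one point from each $V^j$. It may contain several points of the same pigeon.

\subsection{Conflict Graphs}

A line $B$ \emph{admits} a placement $\rho$ if some legal assignment falsifies $B$ and makes all points of $\rho$ true. The \emph{conflict graph} $E_B$ consists of all placements of size at most two that $B$ does not admit. We abbreviate $N_{E_B}$ by $N_B$.

\begin{lemma}\label{lem:graph}
A line $B$ admits a placement $\rho$ if and only if no edge of $E_B$ is contained in $\rho$.
\end{lemma}

\begin{proof}
Subsets of admitted placements are admitted, which gives one direction. For the other we use induction on $|\rho|$, the case $|\rho|\le2$ being the definition. Otherwise take distinct $v_1,v_2,v_3\in\rho$. By induction, for $t=1,2,3$ there is a legal assignment $a_t$ that falsifies $B$ and makes $\rho\setminus\{v_t\}$ true. Their coordinatewise majority makes all of $\rho$ true.

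Being legal and falsifying $B$ is a conjunction of clauses with at most two literals each. If three assignments satisfy such a clause, then two of them satisfy the same literal, and so does the majority. Hence the majority is legal and falsifies $B$.
\end{proof}

\subsection{Fingerprints}

Fix an integer $\kappa\ge2$ and a scale $\lambda>0$. We measure a set of points $Y$ by
\begin{equation}\label{eq:norm}
\norm{Y}=\lambda\Bigl(\sum_i|Y\cap V_i|^\kappa\Bigr)^{1/\kappa}.
\end{equation}
This quantity is monotone and subadditive. For disjoint sets it also satisfies
\begin{equation}\label{eq:super}
\norm{Y\cup Y'}^\kappa\ge\norm{Y}^\kappa+\norm{Y'}^\kappa .
\end{equation}
A \emph{weighting} is a function $\phi$ on $V$ that takes the value $\lambda b_i$ on $V_i$, where $b_i\ge0$ and $\sum_i b_i^{\kappa/(\kappa-1)}\le1$. The weightings form a compact convex set that contains $0$. By H\"older's inequality and its equality case,
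\begin{equation}\label{eq:holder}
\norm{Y}=\max_\phi\phi(Y).
\end{equation}

Given $y>0$, a line $B$ and a set $W\subseteq V$, define
\begin{equation}\label{eq:test}
Y(B,W)=\{v:\{v\}\in E_B\}\;\cup\;N_B(W)\;\cup\;\{v:\norm{N_B(v)\setminus N_B(W)}>y\}.
\end{equation}
The next lemma concerns points that would have large side effects if they were made true. It says that they all lie in one such set with a small ``fingerprint'' $W$, and that this set meets a given set $A$ only inside the cover.

\begin{lemma}[Fingerprint lemma]\label{lem:finger}
Let $X$ be a cover of $E_B$, let $\rho,A\subseteq V$ with $\rho\cap X=\emptyset$, and let $t>0$. There is a set $W$ with
\[
|W|\le|\rho|+\frac{|A|}{t}\ln|V|+1+\Bigl(\frac{\norm X}{y}\Bigr)^{\kappa}
\]
such that $Y=Y(B,W)$ has the following properties.
\begin{enumerate}
\item $Y\cap A\subseteq X$.
\item $Y$ contains every point $v$ such that $\{v\}\in E_B$, or $v\in N_B(\rho)$, or $\norm{N_B(v)\setminus X}>y$, or $v$ has more than $t$ neighbours in $A\setminus X$.
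\end{enumerate}
\end{lemma}

\begin{proof}
Start with $W=\rho$. We will add only points of $A\setminus X$, so by \eqref{eq:outside} we have $N_B(W)\subseteq X$ throughout.

First consider the points that have more than $t$ neighbours in $A\setminus X$ and are not yet in $N_B(W)$. By averaging, some $a\in A\setminus X$ is adjacent to at least a $t/|A|$ fraction of them. Add $a$ to $W$ and repeat. After at most $(|A|/t)\ln|V|+1$ steps, no such point is left.

Next, as long as some $a\in A\setminus X$ has $\norm{N_B(a)\setminus N_B(W)}>y$, add it to $W$. By \eqref{eq:super} each step raises $\norm{N_B(W)}^\kappa$ by more than $y^\kappa$. This quantity never exceeds $\norm X^\kappa$, so there are at most $(\norm X/y)^\kappa$ steps.

A point of $A\setminus X$ is not a loop and is not in $N_B(W)\subseteq X$. By the stopping rule it is not in the third set of \eqref{eq:test} either. This proves the first property. The second follows from $\rho\subseteq W$, the first phase, and $N_B(v)\setminus X\subseteq N_B(v)\setminus N_B(W)$.
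\end{proof}

\section{Lower Bounds for Weak Graph PHP Formulas in Res(2)}
\label{sec:lb}

We now make the outline from the introduction precise. We first give the definitions and state three lemmas. The lower bounds are derived from them in Section~\ref{sec:formal}, and the lemmas are proved afterwards. Set
\begin{gather*}
\kappa=\Bigl\lceil\frac{8\log m}{\log d}\Bigr\rceil,\qquad
\alpha=d^{1/(160\kappa)},\qquad \beta=m^{1/\kappa},\qquad R=\lfloor\log_{10}\alpha\rfloor,\\
\lambda=10^R/d,\qquad y=\alpha^{-9},\qquad K=\alpha^{25\kappa}\beta .
\end{gather*}
Since $\beta\le d^{1/8}$ and $10^R\le\alpha$, we have
\begin{equation}\label{eq:par}
d\ge\alpha^{80\kappa}\beta^4,\qquad \norm V\le\alpha\beta,\qquad \norm{V^j}\le\alpha\beta/d\quad\text{for every hole }j .
\end{equation}
Our aim is to derive a contradiction from the \emph{standing assumption}
\begin{equation}\label{eq:assume}
\alpha\ge\alpha_0\qquad\text{and}\qquad L<\alpha^R,
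\end{equation}
where $\alpha_0$ is a sufficiently large absolute constant. By \eqref{eq:mL} we have $|V|=md\le L^2$. So under \eqref{eq:assume} the quantities $R$, $\ln L$ and $\ln|V|$ are all $O(\log^2\alpha)$, and we use this freely.

A \emph{test set} is a set $Y(B,W)$ where $B$ is a line of $\pi$ and $|W|\le3\alpha^3K$.

\begin{definition}[State]
A \emph{state} consists of a \emph{current line} $F$ of $\pi$, sets of points $\rho$, $A$ and $X$, and a \emph{surcharge} $\psi:V\to\mathbb R_{\ge0}$, such that
\begin{enumerate}
\item $\rho\cup A$ is a placement, and
\item $X$ is a cover of $E_F$ that is disjoint from $\rho$.
\end{enumerate}
The points of $A$ are called \emph{guards}, and we write $\chi(v)=[v\in A]/K$. The set $Z$ of \emph{reserved} points is the union of the sets $V^j$ that intersect $\rho\cup A$.
\end{definition}

By Lemma~\ref{lem:graph}, the current line of a state admits $\rho$.

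\begin{definition}[Certificate and cost]
In a given state, a weighting $\phi$ defines the capacities
\begin{equation}\label{eq:cap}
c_\phi(v)=\begin{cases}\infty&\text{if }v\in\rho,\\
\psi(v)+\chi(v)\,[v\notin X]+\phi(v)\,[v\notin X\cup Z]&\text{otherwise.}\end{cases}
\end{equation}
A \emph{certificate} for a line $B$ is a pair $(\mu,\phi)$, where $\phi$ is a weighting and $\mu:E_B\setminus E_F\to\mathbb R_{\ge0}$ respects $c_\phi$. Its \emph{mass} is $|\mu|$. The \emph{cost} of a set $X'\subseteq V\setminus\rho$ is
\begin{equation}\label{eq:cost}
\cost(X')=\psi(X')+\chi(X'\setminus X)+\norm{X'\setminus(X\cup Z)}=\max_\phi c_\phi(X').
\end{equation}
\end{definition}

Certificates can be scaled down to any smaller mass. A line that does not admit $\rho$ has certificates of every mass, because it has an edge inside $\rho$, and such an edge is not in $E_F$.

\begin{definition}[Risky points and plantable edges]
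A point $v\notin\rho$ is \emph{risky} if at least one of the following holds:
\begin{enumerate}
\item[(R1)] $v\in Z\setminus A$;
\item[(R2)] $\{v\}\in E_F$ or $v\in N_F(\rho)$;
\item[(R3)] $\norm{N_F(v)\setminus X}>y$ or $\chi(N_F(v)\setminus X)>y$.
\end{enumerate}
A placement $e$ of size at most two is \emph{plantable} if $e\notin E_F$ and $e$ contains no risky point.
\end{definition}

A plantable edge may well contain points of $X$. We change states by four operations.

\begin{description}
\item[Guard$(\phi)$,] for a weighting $\phi$. Let $\psi_0(v)=\alpha^2\phi(v)\,[v\notin X\cup Z]$. Choose a placement $A_0\subseteq V\setminus(X\cup Z)$ with $|A_0|\le4\alpha^{13}\beta K$ such that
\begin{equation}\label{eq:net}
\alpha^{10}K\,\psi_0(Y)\le2|A_0\cap Y|+\alpha^4K\qquad\text{for every test set }Y .
\end{equation}
Replace $\psi$ by $\psi+\psi_0$ and $A$ by $A\cup A_0$.
\item[Lock$(a)$,] for a guard $a\notin X\cup\rho$. Add $a$ to $\rho$.
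\item[Plant$(e)$,] for a plantable $e$. Replace $\rho$ by $\rho\cup e$ and $X$ by $(X\setminus e)\cup N_F(e)$.
\item[Move$(F',X')$,] for a line $F'$ and a cover $X'\subseteq V\setminus\rho$ of $E_{F'}\setminus E_F$. Replace $F$ by $F'$ and $X$ by $X\cup X'$. The cost of the move is $\cost(X')$, computed before the move.
\end{description}

Each operation produces a state. This is immediate except for Plant$(e)$, which we now check. Every point of $e$ is in $\rho\cup A$ or outside $Z$, so $\rho\cup A\cup e$ is a placement. No point of $e$ is a loop of $E_F$, and all neighbours of points of $e$ are put into the new $X$, so the new $X$ is a cover. Finally, $N_F(e)$ is disjoint from $e$ because $e\notin E_F$. It is disjoint from $\rho$ by (R2) and because $\rho$ contains no edge of $E_F$.

Observe that $\rho$, $A$, $Z$ and $\psi$ only grow, and that a point leaves $X$ only by entering $\rho\subseteq Z$. In particular, $X\cup Z$ only grows.

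A \emph{run} is a sequence of operations applied to the \emph{initial state}, in which $F$ is the last line $\bot$, the sets $\rho,A,X$ are empty and $\psi=0$. This is a state because $\bot$ admits every placement, so that $E_\bot=\emptyset$. A run is \emph{within budget} if it has at most $\alpha^2$ Guard operations, at most $\alpha^3K$ Lock operations and at most $\alpha^5$ Plant operations, and if its moves have total cost at most $8\alpha/9$.

The first lemma says that guards can always be found.

\begin{lemma}\label{lem:guard}
In every state and for every weighting $\phi$, there is a set $A_0$ as required by \textup{Guard}$(\phi)$.
\end{lemma}

The second lemma says that certificates hardly wear out between moves, and that almost all of their edges can be planted.

\begin{lemma}[Planting lemma]\label{lem:plant}
Consider a run within budget. Suppose that $(\mu,\phi)$ is a certificate for $B$ at some time during the run, and that no move is made after that time. Then in the final state $B$ has a certificate $(\mu',\phi)$ such that $\mu'\le\mu$, $|\mu'|\ge|\mu|-\alpha^{-3}$, and $\mu'$ is supported on plantable edges.
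\end{lemma}

The third lemma describes one stage. For $0\le r\le R$, call a state \emph{$r$-good} if its current line $F$ is not an axiom and the set of lines before $F$ that have no certificate of mass $10^r$ contains no axiom and has size at most $L\alpha^{r-R}$.

\begin{lemma}[Stage lemma]\label{lem:stage}
Let $1\le r\le R$ and $\theta=10^{r-1}$. Suppose that a run ends in an $r$-good state, and that it would remain within budget after a further
\begin{itemize}
\item $2\alpha$ Guard operations,
\item $8\theta\alpha^2K$ Lock operations,
\item $2\alpha(2\alpha^3\ln L+1)$ Plant operations, and
\item one move of cost $8\theta$.
\end{itemize}
Then it can be extended, using at most this allowance, to a run that ends in an $(r-1)$-good state.
\end{lemma}

\subsection{Formal Statements of the Lower Bounds}
\label{sec:formal}

We first show how the lemmas yield the main theorem.

\begin{theorem}\label{th:main}
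There is an absolute constant $\gamma>0$ such that the following holds. Let $G$ be a bipartite graph of minimum left degree at least $d\ge2$, and let $\pi$ be a semantic $\Res(2)$ refutation of $\PHP(G)$ of length $L$ that contains the axioms of $m$ pigeons. Then
\[
\log L\ \ge\ \gamma\,\frac{\log^4d}{\log^2m}.
\]
\end{theorem}

\begin{proof}
Assume \eqref{eq:assume}. We claim that the initial state is $R$-good. The line $\bot$ is not an axiom, so we only have to certify the axioms. A line that is true under all legal assignments admits no placement, and hence has certificates of every mass. For the axiom of pigeon $i$, every $\{v\}$ with $v\in V_i$ is an edge. Take $\phi=\lambda$ on $V_i$ and $0$ elsewhere, and put mass $\lambda$ on each of these loops. This is a certificate of mass $\lambda d=10^R$.

Apply Lemma~\ref{lem:stage} for $r=R,R-1,\dots,1$. Since $\sum_{r=1}^R8\cdot10^{r-1}\le8\alpha/9$, the allowances add up to at most $2\alpha R\le\alpha^2$ Guard operations, $\alpha^3K$ Lock operations, $2\alpha R(2\alpha^3\ln L+1)\le\alpha^5-2$ Plant operations, and moves of total cost $8\alpha/9$. So we reach a $0$-good state within budget, with two Plant operations to spare.

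As $L\alpha^{-R}<1$, every line before the current line $F$ now has a certificate of mass $1$. The line $F$ is not an axiom, so it has premises $B_1$ and $B_2$. By Lemma~\ref{lem:plant} there is a plantable edge of $E_{B_1}$, and we plant it. By the same lemma there is then a plantable edge of $E_{B_2}$, and we plant that as well. In the resulting state neither premise admits $\rho$, while $F$ does. But a legal assignment that falsifies $F$ must falsify one of the premises. This is a contradiction.

Hence either $\alpha<\alpha_0$ or $L\ge\alpha^R$. Since $L\ge2$, in both cases $\log L=\Omega(\log^2\alpha)$. Finally, $m>d$ gives $\kappa\le9\log m/\log d$, and so $\log\alpha\ge\log^2d/(1440\log m)$.
\end{proof}

Theorem~\ref{th:graph} follows because $\pi$ cannot use more pigeons than $G$ has. The other two theorems of the introduction are obtained by taking $d=n$ in the next corollaries.

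\begin{corollary}[Implies Theorem~\ref{th:poly}]
If $G$ has minimum left degree at least $d\geq 2$ and at most $d^C$ pigeons, then every semantic $\Res(2)$ refutation of $\PHP(G)$ has length at least $d^{(\gamma/C^2)\log d}$.
\end{corollary}

\begin{proof}
Substitute $\log m\le C\log d$ in Theorem~\ref{th:main}.
\end{proof}

\begin{corollary}[Implies Theorem~\ref{th:any}]
If $G$ has minimum left degree at least $d\geq 2$, then every semantic $\Res(2)$ refutation of $\PHP(G)$ has length $\exp(\Omega(\log^{4/3}d))$, regardless of the number of pigeons.
\end{corollary}

\begin{proof}
By \eqref{eq:mL} we have $m\le L$, so Theorem~\ref{th:main} gives $\log^3L\ge\gamma\log^4d$.
\end{proof}

For $\PHP^m_n$, the bound of Theorem~\ref{th:main} is superpolynomial in the size of the formula as long as $\log m=o(\log^{4/3}n)$.

\subsection{Guards and Plantable Edges}

In this subsection we prove Lemmas~\ref{lem:guard} and~\ref{lem:plant}.

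\begin{proof}[Proof of Lemma~\ref{lem:guard}]
Let $p=\alpha^{10}K\psi_0$. By \eqref{eq:holder} and \eqref{eq:par}, we have $p(V)\le\alpha^{13}\beta K$ and $p(V^j)\le\alpha^{13}\beta K/d<1$ for every hole $j$. Put each point $v$ into $A_0$ independently with probability $p(v)$. Then $A_0$ avoids $X\cup Z$. We bound the probabilities of three bad events.

First, by Markov's inequality, $|A_0|>4\alpha^{13}\beta K$ with probability at most $1/4$.

Second, the probability that $A_0$ is not a placement is at most
\[
\sum_jp(V^j)^2\le p(V)\max_jp(V^j)\le\frac{\alpha^{26}\beta^2K^2}{d}=\frac{\alpha^{26+50\kappa}\beta^4}{d}\le\frac14 .
\]

Third, \eqref{eq:net} holds trivially for a test set with $p(Y)\le\alpha^4K$. For any other test set, Fact~\ref{fact:chernoff} shows that it fails with probability at most $\exp(-\alpha^4K/8)$. There are at most $L(|V|+1)^{3\alpha^3K}=\exp(O(\alpha^3K\log^2\alpha))$ test sets, so \eqref{eq:net} fails for some test set with probability at most $1/4$.

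With positive probability none of the three events occurs.
\end{proof}

We next record what the budget implies.

\begin{lemma}\label{lem:bounds}
In every state of a run within budget,
\[
|A|\le4\alpha^{15}\beta K,\qquad|\rho|\le2\alpha^3K,\qquad\norm Z,\ \psi(Z)\le\alpha^{-4},\qquad\norm X,\ \chi(X)\le\alpha .
\]
Moreover, the sets of points that the Plant operations add to $X$ have norms summing to at most $2\alpha^{-4}$. Their $\chi$-weights, each taken at the time of the operation, also sum to at most $2\alpha^{-4}$.
\end{lemma}

\begin{proof}
The bound on $|A|$ is immediate, and $|\rho|\le\alpha^3K+2\alpha^5\le2\alpha^3K$. So $Z$ is a union of at most $5\alpha^{15}\beta K$ sets $V^j$. Each of these has norm at most $\alpha\beta/d$. It also has $\psi(V^j)\le\alpha^5\beta/d$, because each of the at most $\alpha^2$ Guard operations adds at most $\alpha^2\norm{V^j}$. By \eqref{eq:par}, both $\norm Z$ and $\psi(Z)$ are therefore at most $5\alpha^{20}\beta^2K/d\le\alpha^{-4}$.

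Plant$(e)$ adds to $X$ the sets $N_F(v)\setminus X$ for $v\in e$. Such a set is empty if $v\in\rho$, by \eqref{eq:outside}. Otherwise its norm and its $\chi$-weight are at most $y$, by (R3). Over the whole run this gives at most $2\alpha^5y=2\alpha^{-4}$ for each of the two sums.

A point enters $X$ only through a Plant operation or a move. The points outside $Z$ that a move adds have norm at most the cost of the move, so $\norm X\le8\alpha/9+2\alpha^{-4}+\norm Z\le\alpha$. New guards are chosen outside $X$, so in the same way $\chi(X)\le8\alpha/9+2\alpha^{-4}\le\alpha$.
\end{proof}

The following lemma is the reason for having guards. The surcharge on $X$ can be large enough for $X$ to contain a whole certificate. The surcharge on the risky points, however, is always negligible.

\begin{lemma}\label{lem:risky}
In every state of a run within budget, the set of risky points has $\psi$-weight at most $3\alpha^{-4}$.
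\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:finger} to the current line and to $X$, $\rho$ and $A$, with $t=yK$. By Lemma~\ref{lem:bounds}, the fingerprint has size
\[
|W|\le2\alpha^3K+4\alpha^{24}\beta\ln|V|+1+\alpha^{10\kappa}\le3\alpha^3K .
\]
So $Y=Y(F,W)$ is a test set. It contains every point that satisfies (R2) or (R3), and $|Y\cap A|\le K\chi(X)\le\alpha K$.

Now sum \eqref{eq:net} over the at most $\alpha^2$ Guard operations of the run. Their sets $A_0$ are disjoint, so
\[
\alpha^{10}K\,\psi(Y)\le2|A\cap Y|+\alpha^6K\le2\alpha^6K .
\]
Thus $\psi(Y)\le2\alpha^{-4}$. Points that satisfy (R1) lie in $Z$, and $\psi(Z)\le\alpha^{-4}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:plant}]
Since no move is made, the current line does not change. Let $P$ be the set of points that are added to $X$ after the time in question, all of them by Plant operations. Let $\chi_{\mathrm{old}}$ be the function $\chi$ at that time, and let $\rho$ and $Z$ refer to the final state.

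Points of $\rho$ have infinite capacity in the final state. At any other point $v$, the capacity \eqref{eq:cap} has dropped by at most
\[
\chi_{\mathrm{old}}(v)\,[v\in P]+\phi(v)\,[v\in P\cup Z].
\]
By Lemma~\ref{lem:bounds}, these amounts sum to at most $5\alpha^{-4}$. So Fact~\ref{fact:trim} turns $\mu$ into a certificate for the final state, at a loss of at most $5\alpha^{-4}$ in mass.

Now consider a risky point $v$ of the final state. If it satisfies (R1), then it is reserved and is not a guard. If it satisfies (R2) or (R3), then it lies in $X$ by \eqref{eq:outside}. In either case $c_\phi(v)=\psi(v)$. By Lemma~\ref{lem:risky}, deleting all edges that contain a risky point loses at most $3\alpha^{-4}$ more. The remaining edges are plantable, and the total loss is at most $8\alpha^{-4}\le\alpha^{-3}$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:stage}}

We start by showing that a line without a certificate can be reached by a cheap move.

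\begin{lemma}\label{lem:cover}
If a line $B$ has no certificate of mass $t$, then $E_B\setminus E_F$ has a cover $X'\subseteq V\setminus\rho$ with $\cost(X')\le2t$.
\end{lemma}

\begin{proof}
No edge of $E_B\setminus E_F$ lies inside $\rho$, since otherwise there would be certificates of every mass. So the polytope $Q$ of fractional covers of $E_B\setminus E_F$ that vanish on $\rho$ is nonempty. Let $g(z,\phi)=\sum_{v\notin\rho}c_\phi(v)z(v)$. By Fact~\ref{fact:lp}, we have $\min_{z\in Q}g(z,\phi)\le t$ for every weighting $\phi$.

The function $g$ is affine in each argument, and both arguments range over compact convex sets. By the minimax theorem, a single $z\in Q$ satisfies $g(z,\phi)\le t$ for all $\phi$. Edges have at most two points, so $X'=\{v:z(v)\ge1/2\}$ is a cover. It satisfies $c_\phi(X')\le2t$ for all $\phi$, and the claim follows from \eqref{eq:cost}.
\end{proof}

Now suppose that we are in an $r$-good state with current line $F$. Let $\mathcal L$ be the set of lines before $F$ that have no certificate of mass $10\theta$, and let $\ell=L\alpha^{r-R}$. Thus $|\mathcal L|\le\ell$, and $\mathcal L$ contains no axiom. The set $\mathcal L$ stays fixed during the stage. We first \emph{mark} some of its lines in a number of rounds, and then make at most one move.

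\paragraph{The rounds.}
Initially no line is marked. At the beginning of a round, let $\mathcal M$ be the set of unmarked lines in $\mathcal L$ that have a certificate of mass $4\theta$ in the present state. If $|\mathcal M|\le\ell/(2\alpha)$, the rounds end. Otherwise mark every $B\in\mathcal M$ and record a certificate $(\mu_B,\phi_B)$ of mass exactly $4\theta$ for it. Recorded certificates are never altered. Put
\[
\bar\mu=\frac1\ell\sum_{B\text{ marked}}\mu_B ,
\]
where the sum is over all lines marked so far in this stage, so that $|\bar\mu|\le4\theta\le\alpha$. Then carry out the following three steps.
\begin{enumerate}
\item Perform Guard$(\phi)$ for $\phi=\ell^{-1}\sum_{B\in\mathcal M}\phi_B$. This is a weighting, since $|\mathcal M|\le\ell$.
\item Lock every guard $a\notin X\cup\rho$ with $\deg_{\bar\mu}(a)\ge1/(\alpha^2K)$.
\item Call a line $B\in\mathcal L$ \emph{crowded} if it admits $\rho$ and $\bar\mu(E_B)\ge\alpha^{-2}$. While there are crowded lines, plant a plantable edge that belongs to $E_B$ for as many crowded lines $B$ as possible.
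\end{enumerate}

We verify, one operation at a time, that this can be done within the allowance. Each round marks more than $\ell/(2\alpha)$ lines, so there are fewer than $2\alpha$ rounds. Step~1 is possible by Lemma~\ref{lem:guard}. The function $\bar\mu$ only grows during the stage and its degrees sum to at most $8\theta$, so at most $8\theta\alpha^2K$ guards are locked in total.

Consider step~3. The run so far is within budget, so Lemma~\ref{lem:plant} applies to each recorded certificate. It shows that $\bar\mu$ has mass at most $\alpha^{-3}\le\alpha^{-2}/2$ on edges that are not plantable. Each crowded line therefore has plantable edges of total $\bar\mu$-mass at least $\alpha^{-2}/2$. As $|\bar\mu|\le\alpha$, some plantable edge belongs to at least a $1/(2\alpha^3)$ fraction of the crowded lines. Once it is planted, these lines no longer admit $\rho$, and no new line becomes crowded. Hence step~3 ends after at most $2\alpha^3\ln L+1$ Plant operations, as required.

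Let $\rho,A,X,Z,\psi,\chi$ now refer to the state at the end of the rounds. If no line was marked, take $\bar\mu=0$. This state has three properties.
\begin{enumerate}
\item[(P1)] $\ell^{-1}\sum_{B\text{ marked}}\phi_B(v)\le\psi(v)/\alpha^2$ for every $v\notin X\cup Z$.
\item[(P2)] $\deg_{\bar\mu}(a)\le\chi(a)/\alpha^2$ for every guard $a\notin X\cup\rho$.
\item[(P3)] $\bar\mu(E_B)\le1/\alpha^2$ for every $B\in\mathcal L$ that admits $\rho$.
\end{enumerate}
For (P1), recall that $X\cup Z$ only grows. Such a point $v$ was thus outside $X\cup Z$ in every round, and it received the full surcharge in each step~1. Property (P2) holds after step~2 of the last completed round. Step~3 preserves it, because it creates no guards and points leave $X$ only by entering $\rho$. Property (P3) is the stopping condition of step~3.

By Lemma~\ref{lem:plant}, in this state every line before $F$ that is not in $\mathcal L$ has a certificate of mass at least $10\theta-\alpha^{-3}$. Likewise, every marked line $B$ has a certificate $(\mu'_B,\phi_B)$ with $\mu'_B\le\mu_B$ and mass at least $4\theta-\alpha^{-3}$.

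\paragraph{The move.}
Let $\mathcal M$ be the final, small set that made the rounds end. Call a line of $\mathcal L$ \emph{calm} if it is neither marked nor in $\mathcal M$. If there is no calm line, then every line before $F$ outside $\mathcal M$ has a certificate of mass $\theta$. The state is then already $(r-1)$-good, and we are done.

Otherwise let $F'$ be the earliest calm line. It has no certificate of mass $4\theta$, and in particular it admits $\rho$. By Lemma~\ref{lem:cover}, there is a cover $X'\subseteq V\setminus\rho$ of $E_{F'}\setminus E_F$ with
\begin{equation}\label{eq:cheap}
\cost(X')\le8\theta .
\end{equation}
Perform Move$(F',X')$. We keep writing $X$ for the set before the move. The move changes capacities only at points of $X'\setminus X$. Since $F'\in\mathcal L$, the new current line is not an axiom. Each line before $F'$ is outside $\mathcal L$, or marked, or in $\mathcal M$, and we treat the first two cases in turn.

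\emph{Lines outside $\mathcal L$.} Take a certificate $(\mu,\phi)$ of mass at least $10\theta-\alpha^{-3}$ from before the move, and delete all edges that intersect $X'$. This loses at most $c_\phi(X')\le8\theta$. The remaining edges are not in $E_F$ and do not meet $X'$, so they are not in $E_{F'}$ either. They also avoid every point whose capacity has changed. Hence they form a certificate in the new state, of mass at least $\theta$.

\emph{Marked lines.} Let $A'=(A\cap X')\setminus X$, and define the \emph{damage} to a marked line $B$ as
\[
\delta_B=\mu_B(E_{F'})+\sum_{a\in A'}\deg_{\mu_B}(a)+\phi_B\bigl(X'\setminus(X\cup Z)\bigr).
\]
Delete from $\mu'_B$ the edges of $E_{F'}$ and the edges that intersect $A'$. Outside $A'$, the move lowers the capacity $c_{\phi_B}$ only at the points $v\in X'\setminus(X\cup Z)$, and there by $\phi_B(v)$. So by Fact~\ref{fact:trim}, the line $B$ has a certificate of mass at least $4\theta-\alpha^{-3}-\delta_B$ in the new state. This is at least $\theta$ whenever $\delta_B\le2\theta$.

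It remains to count the marked lines with larger damage. We bound the three terms of $\delta_B$ on average by (P3), (P2) and (P1), respectively. Together with \eqref{eq:cheap}, this gives
\[
\frac1\ell\sum_{B\text{ marked}}\delta_B\ \le\ \frac{1+\chi(X'\setminus X)+\psi(X')}{\alpha^2}\ \le\ \frac{1+8\theta}{\alpha^2}\ \le\ \frac{9\theta}{\alpha^2}.
\]
Therefore at most $9\ell/(2\alpha^2)\le\ell/(2\alpha)$ marked lines have $\delta_B>2\theta$.

In the new state, a line before $F'$ can lack a certificate of mass $\theta$ only if it is one of these marked lines or belongs to $\mathcal M$. There are at most $\ell/\alpha=L\alpha^{r-1-R}$ such lines. All of them lie in $\mathcal L$, so none is an axiom. The new state is thus $(r-1)$-good, which proves Lemma~\ref{lem:stage} and completes the proof of Theorem~\ref{th:main}.\qed

\section{Concluding Remarks}
\label{sec:concl}

We have shown that the weak pigeonhole principle remains superpolynomially hard when resolution is strengthened to work with 2-DNFs, for any number of pigeons and over any graph whose left degrees are polynomial in the number of holes. Combined with the quasipolynomial upper bound of~\cite{MPW02}, this leaves several natural questions.

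The first is whether the true complexity in $\Res(2)$ is exponential, as we expect. Our argument never takes a point back once it is in $\rho$, and it never discards an old cover. Old certificates survive only because each stage works at a smaller scale than the one before, which limits us to logarithmically many stages. The pseudo-width method avoids such a loss for resolution by letting go of pigeons that have become light. Combining that idea with guards seems the most promising route to a stronger bound.

The second question is what happens in $\Res(k)$ for $k\ge3$. We use $k=2$ in two essential ways. One is the closure under majority in Lemma~\ref{lem:graph}. The other is that the side effects of planting an edge are just the side effects of its two points, which is why single points suffice as guards. With wider terms, two points that are harmless separately can be harmful together, and we do not know how to guard against this.

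Finally, our placements may send a pigeon to many holes, so the proof does not apply once functionality axioms are added. The degree requirement is also far from the constant or polylogarithmic degrees that suffice for resolution on expanders~\cite{BW01,dRNRS25}. It would be interesting to prove $\Res(2)$ lower bounds for functional and perfect matching formulas over such sparse and highly unbalanced graphs.

\end{document}
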